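\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\title{How many finite type invariants do homology spheres have}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem*{maintheorem}{Theorem \ref{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand\Q{{\mathbb Q}}
\newcommand\K{{\mathbb K}}
\newcommand\OO{{\mathcal O}}
\newcommand\EE{{\mathcal E}}
\newcommand\fg{{\mathfrak g}}
\newcommand\fh{{\mathfrak h}}
\newcommand\fp{{\mathfrak p}}
\newcommand\fs{{\mathfrak s}}
\newcommand\cf{{\it cf.}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Sym}{Sym}
\def\nbox{\quad$\Box$}
\numberwithin{equation}{section}

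\begin{document}
\maketitle \sloppy

{\footnotesize
\begin{abstract}
Rational finite type invariants of integral homology 3-spheres form a polynomial algebra. We show that it has $\frac53n+O(1)$ generators of degree $n$.

It follows that the Lie superalgebras $sl_N$, $so_N$ and $D(2,1;a)$ account for all but a bounded number of generators in each degree. We also find the logarithmic asymptotics of the number of all invariants of degree at most $n$.
\end{abstract}
}

\section{Introduction}
\subsection{Invariants of homology spheres. Trivalent graphs}
Let $\OO_n$ be the space of $\Q$-valued invariants of integral homology 3-spheres of order at most $3n$ in the sense of T.~Ohtsuki~\cite{Oh}. We say that such invariants have {\it degree} at most $n$. The quotient $\OO_n/\OO_{n-1}$ is dual to the space of trivalent graphs with $2n$ vertices modulo the AS and IHX relations, \cf~\cite{GO,LMO,Le}. Thus
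\begin{equation}\label{gen}
\sum_{n\ge0}\dim(\OO_n/\OO_{n-1})\,z^n=\prod_{n\ge1}(1-z^n)^{-p_n},
\end{equation}
where $p_n$ is the dimension of the span of the connected graphs. In other words, $p_n$ is the number of primitive invariants of degree $n$. It is also the number of primitive Vassiliev knot invariants of order $n+1$ with two legs. The first values are
$$
1,\ 1,\ 1,\ 2,\ 2,\ 3,\ 4,\ 5,\ 6,\ 8,\ 9,
$$
\cf~\cite{Kn1}. To determine $p_n$ is a basic problem of the theory, \cf~\cite[Chapter~10]{OhP}. The published upper bounds known to us are factorial in $n$, see for example~\cite{Za}.

\subsection{Approach of P.~Vogel. Lie superalgebras}
P.~Vogel~\cite{Vo} identified the space of connected trivalent graphs with a commutative graded algebra $\Lambda$, so that $p_n=\dim\Lambda_{n-1}$. He and J.~Kneissler~\cite{Kn2} constructed a homomorphism $\varphi$ to $\Lambda$ from a ring of symmetric polynomials in three variables. It was conjectured that $\varphi$ is onto; see~\cite{KS} for a recent account. Vogel showed that $\varphi$ is not injective.

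Every simple Lie superalgebra with an even invariant scalar product gives a character of $\Lambda$, and hence a point of the projective plane up to permutation of the coordinates. The families $sl_N$, $so_N$ and $D(2,1;a)$ lie on three lines, and they give the lower bound $p_n\ge\frac53n-O(1)$. We prove that this bound is sharp.

\begin{maintheorem}
One has $p_n=\frac53\,n+O(1)$. \nbox
\end{maintheorem}

Two more lines of the plane could have changed the slope. One contains the exceptional Lie algebras and carries the conjectural series of P.~Deligne~\cite{De}. It would add $1$ to the slope. The other consists of the points that represent $sl_2$. It gives only one character, but its first order neighborhood would add $1/2$. We show that neither line contributes.

\subsection{Main results}
The result of the paper is Theorem~\ref{main}, with its Corollaries~\ref{c1} and~\ref{c2}. We do not compute the bounded term. What we use from~\cite{Vo,Kn2} is stated in Theorems~\ref{vog1} and~\ref{vog2}.

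Sections~\ref{s4} and~\ref{s5} describe diagrams with few legs and show that $\varphi$ is onto. The identities used there come from the theory of sandwiches of A.~Kostrikin and E.~Zelmanov~\cite{Ko,KZ}. Section~\ref{s6} treats the line of $sl_2$. We lift Vogel's relation to a relation between four-legged diagrams, and then close it up in infinitely many ways.

Sections~\ref{s7} and~\ref{s8} treat the exceptional line. We pass to the centralizer of a long root $sl_2$, and find that it violates Vogel's relation. For ordinary Lie algebras this descent, and the Cartan powers that we need for it, were studied in~\cite{DG,LM}. Computer calculations of D.~Thurston had already suggested that the exceptional line has only finitely many points, \cf~\cite{MST}.

\section{Diagrams as formulas}\label{s2}
For $n\ge1$ let $F(n)$ be the rational span of connected unitrivalent graphs with $n$ numbered legs, modulo AS and IHX. By a vertex we always mean a trivalent one. The space $F(2)$ includes the {\it strut}, which has no vertices. Let $F(0)$ be the span of connected trivalent graphs with at least one vertex.

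We write a diagram as a multilinear expression $D(u_1,\dots,u_n)$ in a Lie algebra $\fg$ with an invariant scalar product. A vertex is $\langle[u_1,u_2],u_3\rangle$. A repeated letter $a$ denotes an edge, as in a sum over an orthonormal basis. The capitals $U,V,W,A,\dots$ denote the adjoint operators of $u,v,w,a,\dots$. This is only a notation: every calculation below is a calculation with graphs. Put
$$
Y(u\otimes v)=[u,v],\qquad \lambda u=Ua\otimes a,\qquad
\psi(u\otimes v)=UVa\otimes a=-[a,u]\otimes[a,v].
$$
Let $P$ be the transposition of two factors, and $S=\frac12(1+P)$. Subscripts indicate the legs on which an operation acts. One has
\begin{equation}\label{ihx}
P\psi=\psi P,\qquad \psi(1-P)=\lambda Y.
\end{equation}
Every diagram is invariant:
\begin{equation}\label{inv}
\sum_iD(u_1,\dots,[u,u_i],\dots,u_n)=0.
\end{equation}
A four-legged diagram is also regarded as an endomorphism of $\fg\otimes\fg$, with inputs 1 and~2. The four-legged trees span an irreducible representation of $S_4$ with basis $\psi,\psi P$. We put $\Theta=\tr(Y\lambda)\in F(0)$.

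An element of $F(n)$ is {\it alternating} if $S_n$ acts on it by the sign. Let $\Lambda$ be the alternating part of $F(3)$, a diagram with $2d+1$ vertices having degree $d$. Let $t\in\Lambda_1$ be the triangle, so that $Y\psi=tY$.

\begin{theorem}\label{vog1}
{\rm P.~Vogel~\cite{Vo}.} Insertion of an element of $\Lambda$ at a vertex of a connected diagram does not depend on the vertex, and makes $\Lambda$ a commutative algebra. One has $F(1)=0$. The module $F(0)$ is freely generated by $\Theta$, and the part of $F(2)$ with vertices is freely generated by $Y\lambda$. Insertion of $Y\lambda$ into an edge of a connected diagram with a vertex is multiplication by $2t$. \nbox
\end{theorem}

For $D\in F(n)$, $n\ge3$, identity~\eqref{inv} gives
\begin{equation}\label{sph}
\sum_{j\ne i}D\psi_{ij}=2tD.
\end{equation}
Hence $D\psi_{12}=tD$ if $n=3$, and $D\psi_{12}=D\psi_{34}$ if $n=4$.

\begin{definition}{\rm
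For $n\ge3$ put $N(n)=\sum_{i,j}F(n)\psi_{ij}+\sum_{i,j}F(n-1)Y_{ij}\subset F(n)$. Diagrams in the second sum are said to have a {\it fork}. \nbox}
\end{definition}

\begin{lemma}\label{open}
{\rm (i)} For any leg $i$, a diagram of $F(n)$ with a vertex belongs to $F(n+1)\lambda_i+\sum_jF(n-1)Y_{ij}$.

{\rm (ii)} $N(n)$ contains $tF(n)$. It also contains every connected diagram in which two legs are attached to the same vertex or to adjacent vertices.

{\rm (iii)} Let $B$ be alternating. Then $B\psi=\frac12B\lambda Y$, and the antisymmetrization of $B\lambda$ is zero. \nbox
\end{lemma}

\noindent{\bf Proof:} (i) Remove the vertex of the leg $i$. If the rest is connected, the diagram belongs to $F(n+1)\lambda_i$. Otherwise use~\eqref{inv} to move the leg $i$ through one of the two components. This gives a sum of diagrams with a fork.

(ii) The first assertion is~\eqref{sph}. If the legs $i,j$ are attached to adjacent vertices, the diagram is $\pm D'\psi_{ij}$. If $D'$ is not connected, the argument of (i) gives a sum of diagrams with a fork.

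(iii) The first assertion follows from~\eqref{ihx}. By~\eqref{inv} one has $\sum_iB(u_1,\dots,[u_i,a],\dots,u_k,a)=0$, which is the second one. \nbox

\section{Homomorphism $\varphi$. Main result}\label{s3}
Let $R$ be the ring of symmetric polynomials in $\alpha,\beta,\gamma$ over $\Q$. It is freely generated by
$$
t=\alpha+\beta+\gamma,\qquad \sigma=\alpha\beta+\beta\gamma+\gamma\alpha+2t^2,\qquad
\omega=(t+\alpha)(t+\beta)(t+\gamma).
$$
Put $R_0=\Q[t]\oplus\omega R$. Regard $\psi$ also as a variable of degree one, and put
\begin{equation}\label{q}
q(\psi)=(\psi-\alpha)(\psi-\beta)(\psi-\gamma)=\bigl(\psi(\psi-2t)+\sigma\bigr)(\psi+t)-\omega.
\end{equation}
Define an $R$-linear map $\tau\colon\psi R[\psi]\to R$ by
\begin{equation}\label{tau}
\tau(\psi)=-\tfrac12,\quad\tau(\psi^2)=\tfrac32t,\quad\tau(\psi^3)=\tfrac12t^2,\quad
\tau(\psi^nq)=-(2t)^{n-1}\alpha\beta\gamma\quad(n\ge1).
\end{equation}
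For example, $\tau(\psi^4)=\frac72t^3-\frac32\omega$ and $\tau(\psi^5)=\frac92t^4-2t\omega$. For $u\in R[\psi]$, let $\res u$ be the coefficient of $\psi^2$ in the remainder of $u$ modulo $q$.

\begin{lemma}\label{res}
{\rm (i)} For every $u\in R[\psi]$,
$$
\tau\bigl(\psi(\psi-2t)(\psi+t)u\bigr)=-\tfrac12\,\omega\res\bigl((3\psi-2t)u\bigr).
$$

{\rm (ii)} For every $p\in R$, the product $p\cdot(\psi+t)$ is congruent modulo $q$ to an element of $R_0[\psi]$.

{\rm (iii)} The algebra generated by $t$ and all $\tau(\psi^n)$ is $R_0$. \nbox
\end{lemma}

\noindent{\bf Proof:} Both sides of (i) vanish on multiples of $q$. For $u=1,\psi,\psi^2$ both are equal to $0$, $-\frac32\omega$, $-\frac12t\omega$. This proves (i), and by induction $\tau(\psi^n)\in R_0$.

By~\eqref{q}, $\sigma^k(\psi+t)\equiv\omega\sigma^{k-1}-\psi(\psi-2t)\sigma^{k-1}(\psi+t)$. So $\sigma^k(\psi+t)$ is congruent to a polynomial in $\psi,t,\omega,\dots,\omega\sigma^{k-1}$, which gives (ii). Taking $u=\sigma^k\psi$ in (i), we see by induction on $k$ that $\omega\sigma^k$ belongs to the algebra in (iii). \nbox

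\begin{theorem}\label{vog2}
{\rm P.~Vogel~\cite{Vo}, J.~Kneissler~\cite{Kn2}.}

{\rm (i)} There is a homomorphism of graded algebras $\varphi\colon R_0\to\Lambda$ such that $\varphi(t)=t$ and $\tr(\psi^nS)=\varphi(\tau(\psi^n))\,\Theta$ for $n\ge1$.

{\rm (ii)} The character of $\Lambda$ given by a Lie superalgebra of the table, composed with $\varphi$, is the evaluation at the indicated point $(\alpha,\beta,\gamma)$.
\begin{center}{\rm
\begin{tabular}{|c|c|c|c|}
\hline
$sl_N$&$so_N$&$D(2,1;a)$&$F_4,\ E_6,\ E_7,\ E_8$\\
\hline
$(-2,2,N)$&$(-2,4,N-4)$&$(1,a,-1-a)$&$(-2,m+4,2m+4)$, $m=1,2,4,8$\\
\hline
\end{tabular}}
\end{center}

{\rm (iii)} There is a non-zero element $\zeta\in\Lambda_{15}$ with $t\zeta=0$. \nbox
\end{theorem}

Part (i) is usually stated for the ladders $x_n\in\Lambda_n$, which satisfy $\tr\psi^{n+1}=x_n\Theta$. It says that $x_n=\varphi(\tau(\psi^{n+1})+\frac12t^n)$; for instance, $x_3=\varphi(4t^3-\frac32\omega)$. In (ii) the scalar products are suitably normalized. Part (iii) is also recalled in~\cite{PM}.

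\begin{notation}{\rm
We write $I=\ker\varphi$ and
\begin{gather*}
Q_{sl}=\prod(\alpha+\beta),\qquad Q_{so}=\prod(\alpha+2\beta),\qquad Q_{exc}=\prod(3\alpha-2t),\\
G=\omega\, t\,Q_{sl}Q_{so}.
\end{gather*}
Each product is over the distinct factors obtained by permuting $\alpha,\beta,\gamma$. The degrees are $3$, $6$, $3$ and $13$. \nbox}
\end{notation}

\begin{lemma}\label{low}
One has $I\subset GR$. Moreover $I_n=0$ for $n\le15$, and $I_{16}\subset\Q\cdot GQ_{exc}$. \nbox
\end{lemma}

\noindent{\bf Proof:} A homogeneous $p\in I$ vanishes at $sl_2$, where $\omega=0$ and $t\ne0$. So $p\in\omega R$. It also vanishes at infinitely many points of each of the first three lines of the table. Hence $G$ divides $p$. The quotient $p/G$ vanishes at the four exceptional points, which lie on the line $3\gamma=2t$. If its degree is at most 3, it vanishes on this line, and so it is divisible by $Q_{exc}$. \nbox

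\begin{theorem}\label{main}
One has $p_n=\frac53\,n+O(1)$. \nbox
\end{theorem}

We have to show that $\varphi$ is onto and that $GR/I$ has bounded dimension in each degree. Note that $I$ is an ideal of $R_0$, but a priori not of $R$. The theorem is deduced in Section~\ref{s9} from Corollary~\ref{onto} and Propositions~\ref{sl2} and~\ref{exc}.

\section{Diagrams without neighboring legs}\label{s4}
\begin{proposition}\label{sign}
For $n\ge3$, the group $S_n$ acts on $F(n)/N(n)$ by the sign. Equivalently, every element of $F(n)$ is the sum of an alternating element and an element of $N(n)$. \nbox
\end{proposition}

\noindent{\bf Proof:} We use induction on the number $v$ of vertices, for all $n$ at once.

Label the legs 1 and 2 by the same letter $e$, which amounts to symmetrizing in them. Label the other legs by $u_3,\dots,u_n$. Call a diagram {\it short} if a leg $e$ and another labeled leg are attached to the same vertex or to adjacent vertices. Modulo short diagrams,
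$$
E^2=0,\qquad EU_i=U_iE=0,\qquad[e,u_i]=0.
$$
A {\it state} is a diagram with free ends, obtained from $\lambda e\otimes u_3\otimes\dots\otimes u_n$ by a sequence of operations $\psi$, $Y$ and by permutations of the ends. It contains one of the two legs $e$.

\smallskip
{\it Step 1. For every free end $w$ of a state one has, modulo short diagrams,}
\begin{equation}\label{good}
[e,w]=0,\qquad EW=WE=0.
\end{equation}
This means that attaching the second leg $e$ to the end $w$, by $Y$ or by $\psi$, gives a combination of short diagrams.

First note that if $EW=WE=0$, then $[w,[e,a]]=0$. Taking the adjoint operator gives
\begin{equation}\label{sand}
EAW=-WAE.
\end{equation}
For $w=e$ we get $EAE=0$, hence $E[E,A]=0$. So~\eqref{good} holds for the ends of $\lambda e$. It also holds for the $u_i$.

Suppose it holds for two ends $w,w'$. Then it clearly holds for $[w,w']$. The first end of $\psi(w\otimes w')$ is $WW'a$. It is killed by $E$, and by~\eqref{sand}
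$$
E\,[W,[W',A]]=EAW'W=-W'AEW=0.
$$
The product in the other order is the transpose, up to sign. The second end is treated in the same way, since $P\psi=\psi P$. Each of these identities expresses a tree as a combination of trees in which $e$ is attached directly to one end of the previous state. So they hold no matter how the ends are connected inside the state.

\smallskip
{\it Step 2. Let $\xi$ be a state with $k$ ends, obtained by at least one operation $\psi$ or $Y$. Let $C\in F(k+1)$ be such that $C(e,\xi)$ has $v$ vertices. Then $C(e,\xi)\in N(n)$.}

By Lemma~\ref{open}(ii), short diagrams can be ignored. We use a second induction, on the number of vertices of $C$. For a given number, we first treat the states whose last operation is $Y$.

Suppose the last operation produces the end $[w,w']$. If $C$ is the strut, then $C(e,\xi)=\langle[e,w],w'\rangle$, and Step~1 applies. Otherwise apply Lemma~\ref{open}(i) to $C$ at this end, and replace $\lambda Y$ by $\psi(1-P)$. Each term either vanishes by Step~1 or has the form $C'(e,\xi')$, where $\xi'$ is a state of the same kind and $C'$ has fewer vertices.

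Suppose the last operation is $\psi$, so that $k\ge2$. If $k=2$, then $C\psi=tC$, and the whole diagram lies in $tF(n)\subset N(n)$. Let $k\ge3$. By the main induction, $C$ is the sum of an alternating element $B$ and of terms $C'\psi$, $C'Y$. These terms are covered by Step~1 if the operation involves $e$, and by the second induction otherwise.

It remains to consider $B\psi=\frac12(B\lambda)Y$. The element $B\lambda\in F(k)$ has fewer than $v$ vertices, and its antisymmetrization is zero. By the main induction it belongs to $N(k)$. So it is a sum of terms $C'\psi$ and $C''Y$, where $C'$ has fewer vertices than $C$ and $C''$ has as many. Again either Step~1 applies, or we obtain a case already treated.

\smallskip
{\it Step 3.} Let $D\in F(n)$ have $v$ vertices. By Lemma~\ref{open}(i) we may assume that $D=D'\lambda_1$. By induction $D'=B+D''$, with $B$ alternating and $D''\in N(n+1)$. By Steps 1 and 2, the symmetrization of $D''\lambda_1$ in the legs 1 and 2 belongs to $N(n)$. The same holds for the legs 1 and $j$, for any $j$. So $D''\lambda_1$ is alternating modulo $N(n)$.

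The element $B\lambda_1$ is antisymmetric in the legs 2 and 3. Hence the transposition $(23)$ acts on $F(n)/N(n)$ by $-1$, and so do its conjugates. \nbox

\section{Diagrams with three, four and five legs}\label{s5}
Let $M\subset F(4)$ be the $\Lambda$-span of the elements $\psi^nS$, $n\ge1$. Let $\widetilde M$ be the span of all renumberings of the elements of $M$. It contains the trees. The elements of $M$ are invariant under a subgroup of order 8 of $S_4$. Therefore $\widetilde M$ contains only the trivial and the two-dimensional representations. In particular, it has no non-zero element antisymmetric in three legs.

\begin{proposition}\label{few}
{\rm (i)} $F(3)=\Lambda$.

{\rm (ii)} $F(4)=\widetilde M$ and $F(4)S=M$.

{\rm (iii)} $F(5)$ is spanned by alternating elements and by diagrams with a fork. \nbox
\end{proposition}

\noindent{\bf Proof:} We use Proposition~\ref{sign} and prove the three statements together, by induction on the number of vertices.

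(i) One has $F(2)Y\subset\Lambda$, and $D\psi=tD$ for $D\in F(3)$.

(ii) The space $N(4)$ is spanned by $\Lambda$-multiples of trees and by elements $D\psi_{ij}$ with $D\in\widetilde M$. Since $D\psi_{12}=DS\psi+\frac12D\lambda Y$ and $DS\in M$, we get $N(4)\subset\widetilde M$.

Next we show that $D\psi_{ij}S\in M$. This is clear for $ij=12$ and $34$, and the other cases reduce to $ij=13$. In the trivial and the two-dimensional representations, every vector is the sum of a $(12)$-symmetric and a $(13)$-antisymmetric one. If $D$ is of the first kind, then
$$
D\psi_{13}S=\tfrac12D(\psi_{13}+\psi_{23})=\tfrac12D(2t-\psi_{12})\in M.
$$
If $D$ is of the second kind, then $D\psi_{13}$ is a multiple of a tree by~\eqref{ihx}.

It remains to see that an alternating element of $F(4)$ is zero. By Lemma~\ref{open}(i) and by (iii), it is a sum of an element of $N(4)$, of terms $DY_{ij}\lambda$, and of a term $B\lambda$ with $B$ alternating. Each $DY_{ij}\lambda$ belongs to $N(4)$. Thus all the terms have zero antisymmetrization.

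(iii) We compute modulo diagrams with a fork. By Lemma~\ref{open}(iii) and induction, it suffices to consider $DY_{ij}\psi_{kl}$ with $D\in F(4)$. This element has a fork unless the two pairs of legs have exactly one leg in common. In that case it is, up to renumbering and sign,
$$
[45]:=D(U_1U_2U_3a,a,u_4,u_5).
$$
Modulo forks the operators $U_1,U_2,U_3$ commute, and their product is antisymmetric. So we may assume that $D$ is antisymmetric in its first two legs. By (ii), $D$ then has the symmetries of a curvature tensor. Define $[ij]=-[ji]$ by renumbering.

Apply~\eqref{sph} at the leg 3 to $D([u_1,u_3],u_2,u_4,u_5)$. By the Bianchi identity, the part of $D(p,u,p',u')$ antisymmetric in $p,p'$ is $\frac12D(p,p',u,u')$. We obtain
$$
2[45]=[52]+[24].
$$
So $3[45]$ is invariant under cyclic permutations of $4,5,2$. This means that $[ij]=[jk]$ for distinct $i,j,k$. Therefore $[12]=[23]=[34]=[42]=[21]$, and all $[ij]$ vanish. \nbox

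\begin{notation}{\rm
For $D\in F(4)$ put $y(D)=D\lambda\in\Lambda$, where $\lambda$ is attached to the legs 1 and 2. Then $y(D)\Theta$ is, up to sign, the result of gluing $D$ to a tree. We give degree $d$ to a four-legged diagram with $2d$ vertices, so that $y$ preserves degrees. \nbox}
\end{notation}

\begin{corollary}\label{onto}
The homomorphism $\varphi$ is onto. It is an isomorphism in degrees at most $15$, and $GQ_{exc}\in I$. \nbox
\end{corollary}

\noindent{\bf Proof:} By Lemma~\ref{open}(i), an element of $\Lambda$ of positive degree has the form $y(D)+t\mu$. Here $D$ is a $\Lambda$-combination of renumberings of the $\psi^nS$. Gluing $\psi^nS$ to a tree gives a rational multiple of $\tr(\psi^{n+1}S)$. Hence $\varphi$ is onto, by Theorem~\ref{vog2}(i) and induction on the degree. By Theorem~\ref{vog2}(iii) we get $I_{16}\ne0$, and Lemma~\ref{low} gives the rest. \nbox

\section{The line $\omega=0$}\label{s6}
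In this section we identify $\Lambda_d$ with $(R_0)_d$ for $d\le15$. Products of such elements are taken in $R_0$ unless we say otherwise.

\begin{lemma}\label{lift}
There is a relation $\sum_i\mu_iD_i=0$ in $F(4)_{16}$, with homogeneous $\mu_i\in\Lambda$ of positive degree, such that $\sum_i\mu_i\,y(D_i)\ne0$ in $R_0$. \nbox
\end{lemma}

\noindent{\bf Proof:} Suppose not. Then the formula
\begin{equation}\label{yt}
\tilde y(\mu D)=\mu\,y(D),\qquad\deg\mu>0,
\end{equation}
defines a linear map from a subspace of $F(4)_{16}$ to $R_0$. It is antisymmetric in the legs 1 and 2. Extend it to $F(4)_{16}$, keeping this property. Let $H=\langle[u_1,u_2],[u_3,u_4]\rangle$. One has $D\psi_{12}=D\psi_{12}S+\frac12y(D)H$ and $y(H)=2t$. Therefore
\begin{equation}\label{yt2}
\tilde y(D\psi_{12})=t\,y(D),\qquad D\in F(4)_{15}.
\end{equation}

We also need disconnected diagrams. For a two-legged diagram $\phi$, put $|\phi|=1$ if $\phi$ is the strut, and $|\phi|=2t\mu$ if $\phi=\mu Y\lambda$. Put $\tilde y(\phi_1\sqcup\phi_2)=\pm|\phi_1||\phi_2|$ when the legs 1 and 2 lie on different components. The sign is the one for which this formula gives $D\lambda$ when $D$ consists of two struts. On diagrams with a one-legged component put $\tilde y=0$.

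Every connected three-legged diagram of degree 16 is $D\lambda$, where $D$ is obtained by removing the vertex of the first leg. We claim that $w(D\lambda)=\tilde y(D)$ is well defined on $\Lambda_{16}$. Only the IHX relation at an edge incident to the removed vertex has to be checked. Remove both ends of this edge. We get a five-legged diagram $C$ with three new legs $1,2,3$ and two old legs $4,5$. We must show that
$$
\Delta(C)=\sum\tilde y(C\lambda)=0.
$$
Here $\lambda$ is attached to two of the new legs, and the sum is over the cyclic permutations of $1,2,3$. It depends only on the antisymmetrization of $C$ in these three legs.

Suppose $C$ is disconnected. If it has a one-legged component, all the terms vanish. Otherwise $C=\phi\sqcup\mu$, with $\phi\in F(2)$ and $\mu\in\Lambda$. Then each term is $|\phi|\mu$ times the corresponding term for the union of a strut and a vertex. The latter terms lie in $\Lambda_1$, and their sum is zero.

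Suppose $C$ is connected. We use Proposition~\ref{few}(iii). Recall that no non-zero element of $F(4)$ is antisymmetric in three legs. So $\Delta(C)=0$ if $C$ is alternating, and also if $C=DY_{45}$. Two kinds of forks remain.

1) Let $C=DY_{12}$. Up to signs and the order of the first two legs, the three diagrams $C\lambda$ are $2tD$, $D\psi_{12}$ and $D\psi_{12}$.

2) Let $C=DY_{14}$; the fork $Y_{15}$ is similar. Number the legs of $D$ so that the remaining two new legs come first and the fork is attached to the third. One of the diagrams $C\lambda$ is $y(D)$ times a tree. The other two contribute $\pm\tilde y\bigl(D(\psi_{13}+\psi_{23})\bigr)=\pm\tilde y\bigl(D(2t-\psi_{12})\bigr)$.

In both cases~\eqref{yt} and~\eqref{yt2} give $\Delta(C)=c\,t\,y(D)$, with a rational number $c$ independent of $D$. The same calculation applies to $y$ in place of $\tilde y$, in every degree, and there the sum is zero by IHX. Taking $D=H$ gives $c=0$.

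Thus $w$ is well defined. In $\Lambda$ we have $y(\zeta H)=2t\zeta=0$. But $w(y(\zeta H))=\tilde y(\zeta H)=2t\zeta$ is non-zero in $R_0$. This is a contradiction. \nbox

\begin{proposition}\label{sl2}
There is an element $p\in R$, not divisible by $\omega^2$, such that $pR\subset I$. \nbox
\end{proposition}

\noindent{\bf Proof:} Take the relation of Lemma~\ref{lift}. Define $z(D)\in\Lambda$ by $\tr(D\psi S)=z(D)\Theta$. The renumberings of $\psi S$ span the trees. So after a renumbering of the legs we may assume that $\sum\mu_iz(D_i)\ne0$ in $R_0$.

By Proposition~\ref{few}(ii), $D_iS=r_i(\psi)S$ with $r_i\in\psi R_0[\psi]$, and then $z(D_i)=\tau(\psi r_i)$. The polynomial $r=\sum\mu_ir_i$ has degree 16 and satisfies
\begin{equation}\label{r}
r(\psi)S=0\ \text{ in }F(4),\qquad\tau(\psi r)\ne0.
\end{equation}
Write $r=\psi s$. Joining the two inputs of $r(\psi)S$ gives $s(2t)\,Y\lambda=0$. Hence $s(2t)\in I_{15}=0$, and $r=\psi(\psi-2t)s_1$ with $s_1$ of degree 14.

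By~\eqref{r}, $\tau(ru)\in I$ for all $u\in R_0[\psi]$. Moreover $\tau(ru)$ depends only on the class of $u$ modulo $q$. By Lemma~\ref{res}, the elements
$$
b_j=\tau\bigl(r\,(\psi+t)\psi^j\bigr)=-\tfrac12\,\omega\res\bigl((3\psi-2t)s_1\psi^j\bigr),\qquad j=0,1,2,
$$
satisfy $b_jR\subset I$.

Suppose that all three are divisible by $\omega^2$. By Lemma~\ref{low} they are then divisible by $\omega G$. The three residues are coordinates of $(3\psi-2t)s_1$ in the free $R$-module $R[\psi]/q$. So this element is divisible by $G$. The determinant of multiplication by $3\psi-2t$ is $Q_{exc}$, which is prime to $G$. Hence $s_1\equiv Gs_2$ modulo $q$, where $s_2$ is a linear form in $\psi$ and $t$.

Evaluate~\eqref{r} on $E_8$. There $t=30$ and $G\ne0$. The roots $-2$ and $12$ of $q$ are eigenvalues of $\psi$ on the symmetric square. So $s_2$ vanishes at both, and $s_2=0$. Then $q$ divides $s_1$, and $\tau(\psi r)=0$, contrary to~\eqref{r}. Thus one of the $b_j$ is the required element. \nbox

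\section{Cartan powers}\label{s7}
In this section and the next one we assume, for a contradiction, that
\begin{equation}\label{hyp}
I\subset Q_{exc}R.
\end{equation}
Let $\K=\Q(m)$ and $(\alpha,\beta,\gamma)=(-2,m+4,2m+4)$, so that $t=3m+6$. By~\eqref{hyp} and Corollary~\ref{onto}, evaluation at this point defines a character $\chi\colon\Lambda\to\Q[m]$. Put
$$
\delta=-\frac{q(2t)}{\alpha\beta\gamma}=\frac{2(3m+7)(5m+8)}{m+4}.
$$

Consider the tensor category whose morphisms are $\K$-combinations of possibly disconnected diagrams. A circle is replaced by $\delta$, and a closed component $\mu\Theta$ by $2t\delta\chi(\mu)$. Let $\EE$ be its quotient by the morphisms all of whose closures vanish. We denote the generating object by $\fg$. In $\EE$ the algebra $\Lambda$ acts by $\chi$, and $Y\lambda=2t$. Let $\kappa(u\otimes v)=\langle u,v\rangle\,a\otimes a$.

\begin{lemma}\label{quad}
In $\EE$ one has $(\psi-\alpha)(\psi-\beta)S=\delta^{-1}(2t-\alpha)(2t-\beta)\,\kappa$. \nbox
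\end{lemma}

\noindent{\bf Proof:} For $u\in\K[\psi]$ put $T(u)=\tr(u(\psi)S)$. Then $T(1)=\frac12\delta(\delta+1)$, and $T=2t\delta\tau$ on $\psi\K[\psi]$. By~\eqref{tau} and the definition of $\delta$, one has $T(\psi^nq)=(2t)^nq(2t)$ for all $n\ge0$. Hence
$$
T(u)=u(2t)+d_\alpha u(\alpha)+d_\beta u(\beta)+d_\gamma u(\gamma)
$$
for some $d_\alpha,d_\beta,d_\gamma\in\K$. Since $3\gamma=2t$, Lemma~\ref{res}(i) with $u=(\psi-\alpha)(\psi-\beta)$ gives $d_\gamma=0$.

So the difference of the two sides has zero trace against $\kappa$ and against all $\psi^nS$, $n\ge0$. By Proposition~\ref{few}(ii), these elements span the endomorphisms of the symmetric square. \nbox

\begin{lemma}\label{cartan}
For every $k\ge1$ there is a self-adjoint idempotent $\pi_k\in\mathrm{End}_\EE(\fg^{\otimes k})$ such that $\pi_kP_{ij}=\pi_k$ and $\pi_k\psi_{ij}=-2\pi_k$ for all $i\ne j$, and $\tr\pi_k\ne0$. \nbox
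\end{lemma}

\noindent{\bf Proof:} The Casimir operator $c=2tk-2\sum_{i<j}\psi_{ij}$ on $\fg^{\otimes k}$ commutes with all morphisms. Put $c_k=2tk+2k(k-1)$. Starting from $\pi_0=1$, $g_0=1$ and $\pi_1=1$, we construct polynomials $g_k$ such that
\begin{equation}\label{rec}
(c-c_{k+1})\,g_k(c)\,(\pi_k\otimes1)=0,\qquad
\pi_{k+1}=\frac{g_k(c)}{g_k(c_{k+1})}\,(\pi_k\otimes1).
\end{equation}
The roots of $g_k$ will belong to $\Q[m]$, and at $m=8$ they will be smaller than $c_{k+1}$.

Let $k\ge1$. Put $n=k+1$ and
$$
\pi=\pi_k\otimes1,\qquad L=\sum_{i\le k}\psi_{in},\qquad J=\sum_{i\le k}P_{in}.
$$
Then $L$ commutes with $\pi$, and $c\pi=\bigl(c_{k+1}-2(L+2k)\bigr)\pi$. We write $\equiv$ for equality modulo sums of morphisms $\pi\lambda_{in}X$, where $\lambda_{in}$ has outputs $i$ and $n$. Since $\pi\lambda_{kn}=\pi\lambda_{kn}(\pi_{k-1}\otimes1)$, such morphisms are killed by $(c-c_k)g_{k-1}(c)$.

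For $i\ne j$ one has $\pi P_{jn}\psi_{in}=-2\pi P_{jn}$. Also $\pi P_{in}\psi_{in}\equiv\pi\psi_{in}$. Hence $\pi J(L+2k-2)\equiv\pi L$. Let $\Sym$ be the symmetrizer of all $n$ factors. Since $\pi(1+J)=n\,\pi\Sym$, we get
\begin{equation}\label{e1}
2(L+k-1)\,\pi\equiv n\,\pi\Sym\,(L+2k-2).
\end{equation}
Let $\rho_\mu$, for $\mu=\beta$ and $\mu=2t$, be the eigenprojectors of $\psi$ on the symmetric square of the factors $k,n$. By Lemma~\ref{quad},
\begin{equation}\label{e2}
(L+2k)\,\pi\Sym=k\,\pi(\psi_{kn}+2)\Sym=k\sum_\mu(\mu+2)\,\pi\rho_\mu\Sym.
\end{equation}
We claim that
\begin{equation}\label{e3}
(L-\mu)\,\pi\rho_\mu\equiv0.
\end{equation}
Let $j<k$, and let $\pi'$ be the projector to the eigenvalue $-2$ in the symmetric square of the factors $j,k$. Then $\pi'P_{jn}\rho_\mu=0$. The sum $\psi_{jn}+\psi_{kn}$ commutes with $\pi'$. Using $P_{jk}P_{jn}=P_{jn}P_{kn}$, we find
$$
0=\pi'(\psi_{jn}+\psi_{kn})P_{jn}\rho_\mu=2\pi'\psi_{jn}P_{jn}\rho_\mu.
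$$
Since $\pi=\pi\pi'$, identity~\eqref{ihx} gives $\pi\psi_{jn}\rho_\mu\equiv0$. This proves~\eqref{e3}.

By \eqref{e1}--\eqref{e3}, $(L+2k)(L+k-1)(L-\beta)(L-2t)\pi\equiv0$. Let $g_k$ be the product of $(c-c_k)g_{k-1}(c)$ and the last three factors, written in terms of $c$. Its roots are as required, and~\eqref{rec} defines a self-adjoint idempotent.

It satisfies $\pi_{k+1}L=-2k\pi_{k+1}$ and $\pi_{k+1}\lambda_{in}=0$. By~\eqref{e3}, $\pi_{k+1}\rho_\mu=0$. Therefore $\pi_{k+1}\psi_{in}=-\pi_{k+1}(1+P_{in})$. Summing over $i$ gives $\pi_{k+1}J=k\pi_{k+1}$, that is, $\pi_{k+1}=\pi_{k+1}\Sym$. The required identities follow.

Finally, \eqref{rec} represents $\pi_k$ by diagrams with coefficients regular at $m=8$. At $m=8$ our values of closed diagrams are those of $E_8$. So we get an operator on the $k$-th tensor power of $E_8$, all positive powers of which have the same trace. Its eigenvalues are therefore 0 and 1. It fixes the $k$-th power of the highest root vector, so its trace is positive. Hence $\tr\pi_k\ne0$ in $\K$. \nbox

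\section{The exceptional line}\label{s8}
\begin{proposition}\label{exc}
The ideal $I$ contains an element not divisible by $Q_{exc}$. \nbox
\end{proposition}

\noindent{\bf Proof:} We keep the assumption~\eqref{hyp}.

\smallskip
{\it Step 1. Adjoining a root subalgebra.} Enlarge $\EE$ by allowing any number of additional unordered legs labeled $e$ and $f$. Impose the relations
$$
\psi(e\otimes e)=-2\,e\otimes e,\qquad\psi(f\otimes f)=-2\,f\otimes f.
$$
The endomorphisms of the unit object form a commutative ring, graded by the number of labeled legs. Gluing $k$ legs $e$ to $k$ legs $f$ through $\pi_k$ respects the relations, and it takes $\langle e,f\rangle^k$ to $\tr\pi_k\ne0$. So the homogeneous element $\langle e,f\rangle$ is not nilpotent, and $\langle e,f\rangle-1$ is not invertible. Impose also $\langle e,f\rangle=1$, and adjoin direct sums and images of idempotents. We obtain a non-zero $\K$-linear tensor category.

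In this category $[e,[e,u]]=-2\langle e,u\rangle e$, and similarly for $f$. So $e$, $h=[e,f]$ and $f$ span a subalgebra $\fs\cong sl_2$, with $\langle h,h\rangle=2$. The cubes of the adjoint operators of $e$ and $f$ vanish. Hence the enveloping algebra of $sl_2$ acts on $\fg$ through the product of the matrix algebras of sizes 1, 2 and 3. This gives an orthogonal decomposition
$$
\fg=\fs\oplus\fh\oplus\fp,\qquad\fp=\K^2\otimes V.
$$
Here $\fh$ is the centralizer of $\fs$, and $V$ is the part of weight 1. One has $[\fp,\fp]\subset\fs\oplus\fh$. The trace of $(\mathrm{ad}\,h)^2$ equals $4t$, and it also equals $8+\dim\fp$. Therefore $\dim\fp=12m+16$ and
$$
\delta':=\dim\fh=\frac{3(2m+3)(3m+4)}{m+4}.
$$

\smallskip
{\it Step 2. A cubic relation for $\fh$.} Write $\psi=\psi^\fs+\psi^\fh+\psi^\fp$, according to the decomposition of $a\otimes a$ in the expression $-[a,u]\otimes[a,v]$. Take the matrix element of Lemma~\ref{quad} between $h\otimes u$ and $h\otimes w$, where $u,w\in\fh$. It gives $\tr_\fp(UW)=2\beta\langle u,w\rangle$. So the diagram $Y\lambda$, evaluated in $\fh$, is the scalar $2t'$, where $t'=t-\beta=2m+2$.

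The operator $\psi^\fs$ equals $-\frac12$ on the symmetric square of $\K^2$, and $\frac32$ on its exterior square. The scalar product on $\fp$ is the product of symplectic forms on $\K^2$ and $V$. Let $V_0$ be the kernel of the latter form in the exterior square of $V$. It is a direct summand, because $\dim V$ is invertible.

The bracket vanishes on the copy of $V_0$ of weight 2 in $\fp\otimes\fp$. By~\eqref{ihx} so does $\psi$. Taking the component in $\fp\otimes\fp$, we get $\psi^\fh=\frac12$ on $V_0$. Consequently $\psi^\fs+\psi^\fh=2$ on the $\fs$-invariant traceless part of the symmetric square of $\fp$.

Let $Z$ be the traceless part of the symmetric square of $\fh$. On $Z$ one has $\psi=\psi^\fh+\psi^\fp$. The first term preserves $Z$, and the second takes values in the part of the symmetric square of $\fp$ just considered. By Lemma~\ref{quad}, $(\psi-\alpha)(\psi-\beta)=0$ on $Z$. The component of this equation in $\fp\otimes\fp$ is
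$$
0=\psi^\fp(\psi^\fh+2-\alpha-\beta)=\psi^\fp(\psi^\fh-m).
$$
Hence $\psi^j(\psi^\fh-m)=(\psi^\fh)^j(\psi^\fh-m)$ on $Z$ for all $j$. It follows that $q'(\psi^\fh)=0$ on $Z$, where $q'$ is the polynomial~\eqref{q} at the point
$$
(\alpha',\beta',\gamma')=(-2,\,m,\,m+4).
$$
The sum of these coordinates is $t'$, and $q'(2t')=-\alpha'\beta'\gamma'\delta'$. So, evaluating diagrams in $\fh$, we have
\begin{equation}\label{cubic}
q'(\psi)S=-\alpha'\beta'\gamma'\,\kappa.
\end{equation}

\smallskip
{\it Step 3. The contradiction.} The map $\mu\mapsto\mu Y\lambda/2t'$ is an algebra homomorphism $\Lambda\to\mathrm{End}(\fh)$. By Theorems~\ref{vog1} and~\ref{vog2}(i), it takes $\varphi(\tau(\psi^n))$ to the partial trace of $\psi^nS/2t'$. Multiply~\eqref{cubic} by $\psi^n$ and take the partial trace. We obtain exactly the recursion~\eqref{tau} at the point $(\alpha',\beta',\gamma')$.

By Lemma~\ref{res}(iii), each $\varphi(p)$ therefore acts on $\fh$ as the scalar $p(-2,m,m+4)$. Take $p=GQ_{exc}$. Then $\varphi(p)=0$ by Corollary~\ref{onto}. On the other hand, $p(-2,m,m+4)$ is a non-zero element of $\K$, since no factor of $p$ vanishes at $(-2,6,10)$. So $\fh=0$. This is impossible, because $\dim\fh$ is invertible and the category is non-zero. \nbox

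\section{Proof of Theorem~\ref{main}}\label{s9}
By Corollary~\ref{onto} and Lemma~\ref{low},
$$
p_{n+1}=\dim\Lambda_n=\dim(R_0/GR)_n+\dim(GR/I)_n.
$$
One has $\dim R_n=\frac1{12}(n+3)^2+O(1)$. So the first summand is
$$
1+\dim R_{n-3}-\dim R_{n-13}=\tfrac53\,n+O(1).
$$

To bound the second summand, consider the homogeneous ideal
$$
\mathfrak a=\{\,p\in R\mid GpR\subset I\,\}
$$
of $R$. Since $\omega R\subset R_0$, it contains $\omega p/G$ for every $p\in I$. By Corollary~\ref{onto}, it contains $\omega Q_{exc}$. By Proposition~\ref{exc}, it contains an element not divisible by $Q_{exc}$. By Proposition~\ref{sl2}, it contains an element not divisible by $\omega$.

The elements $\omega$ and $Q_{exc}$ are irreducible in $R$. So no principal prime ideal contains $\mathfrak a$, and $R/\mathfrak a$ has Krull dimension at most one. Its graded components therefore have bounded dimension. The space $GR/I$ is a quotient of $GR/G\mathfrak a$, so the second summand is bounded. \nbox

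\section{Counting all invariants}\label{s10}
\begin{corollary}\label{c1}
On connected trivalent graphs with $2n$ vertices, the weight systems of $sl_N$, $so_N$ and $D(2,1;a)$ span a subspace whose codimension is bounded independently of $n$. The weight systems of all simple Lie algebras span a subspace of dimension $\frac32n+O(1)$, which is asymptotically nine tenths of the whole. \nbox
\end{corollary}

\noindent{\bf Proof:} The weight system of a character $\chi$ is understood as $\mu\Theta\mapsto\chi(\mu)$. The common kernel of the three families is $GR/I$, which is bounded by Section~\ref{s9}. The common kernel of $sl_N$ and $so_N$ is $\omega Q_{sl}Q_{so}R/I$, and $1+\dim R_{n-3}-\dim R_{n-12}=\frac32n+O(1)$. The symplectic algebras lie on the line of $so_N$, \cf~\cite{Vo}, and the exceptional algebras add at most five dimensions. \nbox

\begin{corollary}\label{c2}
As $n\to\infty$,
$$
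\log\dim\OO_n\sim\frac32\Bigl(\frac{10}3\sum_{k\ge1}k^{-3}\Bigr)^{1/3}n^{2/3}.\quad\Box
$$
\end{corollary}

\noindent{\bf Proof:} Put $b=\frac53\sum_{k\ge1}k^{-3}$. By Theorem~\ref{main}, the logarithm of~\eqref{gen} at $z=e^{-s}$ is asymptotic to $b/s^2$ as $s\to+0$. The series has non-negative coefficients, and $\dim\OO_n$ is the sum of those of index at most $n$. The exponential Tauberian theorem~\cite{Koh} gives $\log\dim\OO_n\sim\min_{s>0}(ns+b/s^2)=\frac32(2b)^{1/3}n^{2/3}$. \nbox

\end{document}
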